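\documentclass[a4paper,11pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\hj}{\hat\jmath}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[The Riemann problem with a curved interface]{Entropy solutions for the multidimensional Riemann problem with a curved interface}
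\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the isentropic Euler equations in dimension $d\geq2$, with piecewise smooth data which jump across a closed hypersurface and do not open a vacuum. For an open and dense set of such data we construct, for a short time, infinitely many bounded entropy solutions which are classical outside a zone of width $O(t)$. No smallness, compatibility or stability condition is needed. In particular the result covers subsonic and three-dimensional vortex sheets. The proof does not solve the free boundary problem. It uses only a Taylor polynomial of the wave pattern at time zero, and absorbs the error into a subsolution.
\end{abstract}

\maketitle

\section{Introduction}

We consider the isentropic flow of a gas in $\R^d$, $d\geq2$. The density $\rho$ and the velocity $u$ are required to satisfy
\begin{align}
\partial_t\rho+\dv(\rho u)&=0,\label{E1}\\
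\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla p&=0,\label{E2}\\
\partial_tE+\dv((E+p)u)&\leq0,\label{E3}\\
(\rho,u)|_{t=0}&=U_0,\label{E4}
\end{align}
where $p=\rho^\gamma$ with $\gamma>1$, and $E=\frac12\rho|u|^2+\frac{p}{\gamma-1}$. The speed of sound is $c_s=\sqrt{p'(\rho)}$. Let $\Gamma$ be a smooth compact hypersurface which separates $\R^d$ into open sets $\Omega^\pm$. Let $n$ be its unit normal and $r$ the signed distance to it, both oriented towards $\Omega^+$. Our initial datum is
\begin{equation}\label{init}
U_0(x)=\begin{cases}U_0^+(x)&x\in\Omega^+,\\U_0^-(x)&x\in\Omega^-,\end{cases}
\end{equation}
where $U_0^\pm=(\rho_0^\pm,u_0^\pm)$ are smooth on $\R^d$, constant outside a compact set, and $\rho_0^\pm>0$. Each of $U_0^\pm$ gives rise to a smooth solution $U^\pm$ for a short time \cite{kato}. The question is how to join these two solutions near $\Gamma$.

\subsection*{The generalized Riemann problem}

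Freezing the data and the normal at $y\in\Gamma$ gives a planar Riemann problem. Its classical solution contains no vacuum precisely if
\begin{equation}\label{novac}
(u_0^+-u_0^-)\cdot n<\tfrac{2}{\gamma-1}\big(c_s(\rho_0^+)+c_s(\rho_0^-)\big)\quad\text{at }y.
\end{equation}
It then consists of two acoustic waves with a vortex sheet between them \cite{dafermos}. Each acoustic wave is a shock, a rarefaction, or absent. Across the sheet the velocity jumps by the \emph{slip} $j_0(y)$, the tangential part of $u_0^+-u_0^-$.

For curved $\Gamma$ one would like to continue this pattern as a free boundary problem. This was done by Majda \cite{majda} for uniformly stable shocks, by Alinhac \cite{alinhac} for rarefactions, and by Coulombel and Secchi \cite{cs} for sufficiently supersonic vortex sheets in two dimensions, in each case for data satisfying compatibility conditions. Superpositions of waves in two dimensions are treated in \cite{chenli,luoyu} and, most recently, in \cite{jialuo}. However, slower vortex sheets in two dimensions, and all vortex sheets in three dimensions, are violently unstable \cite{fm,cs}. For these the free boundary approach has only succeeded with analytic data, see \cite{harabetian}. Since the slip of a general datum does not vanish, local existence for \eqref{E1}--\eqref{init} has remained open.

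\subsection*{Weak solutions}

We work with the usual notion of solution.

\begin{definition}
A pair $(\rho,u)\in L^\infty(\R^d\times(0,t_*))$ with $\operatorname{ess\,inf}\rho>0$ is an \emph{entropy solution} if \eqref{E1}--\eqref{E3} hold in the sense of distributions on $\R^d\times[0,t_*)$, with the initial values of $\rho$, $\rho u$ and $E$ given by $U_0$.
\end{definition}

Convex integration \cite{dls} shows that entropy solutions need not be unique. For a flat interface between constant states, this is known when the classical solution contains a shock \cite{cdk,km} or is a single vortex sheet \cite{ks,horimoto}, whereas pure rarefactions are unique \cite{fk}. These constructions reduce to algebraic relations between finitely many constant states. There are also $L^p$-dense sets of data with infinitely many solutions \cite{cvy,bm}, but there the data are produced by the construction and cannot be prescribed.

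\subsection*{Subsolutions and curved interfaces}

For the Muskat problem, the step from a flat to a curved unstable interface was made in \cite{ccf} by solving an evolution equation for the mixing zone. F\"orster and Sz\'ekelyhidi \cite{fs} observed that no such equation has to be solved. A subsolution is subject only to a strict inequality, and this inequality can absorb the error made by replacing the interface with a Taylor polynomial at $t=0$. Mengual and Sz\'ekelyhidi \cite{ms} applied this idea to incompressible vortex sheets in the plane, and obtained solutions satisfying the global energy inequality. The present paper is built on the same idea.

In our problem the strict inequality costs energy. Because of \eqref{E3} and the requirement that solutions be bounded, this energy must be found locally. It can be taken from a shock or from the slip. Neither is available at the points of
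$$
\Gamma_0=\{y\in\Gamma:\ j_0(y)=0\text{ and the Riemann solution at $y$ contains no shock}\}.
$$
Such points cannot in general be removed by perturbing the data. For instance, the slip of a vortex sheet on a sphere in $\R^3$ always vanishes somewhere. It is at these points that we need the Taylor expansion.

\subsection*{The main result}

We call $y_0\in\Gamma_0$ \emph{regular} if
\begin{itemize}
\item $y_0$ is a simple zero of the slip, that is, $|j_0(y)|\geq c|y-y_0|$ near $y_0$ for some $c>0$; and
\item each acoustic wave is either a non-trivial rarefaction at $y_0$, or absent at all points near $y_0$.
\end{itemize}

\begin{theorem}\label{Mth}
Let $d\geq2$ and $\gamma>1$. Assume that \eqref{novac} holds on $\Gamma$ and that every point of $\Gamma_0$ is regular. Then there exist $A,t_*>0$ and infinitely many entropy solutions of \eqref{E1}--\eqref{init} on $[0,t_*)$ which coincide with $U^\pm$ in $\{\pm r>At\}$. They all have the same density, which is piecewise smooth for $t>0$. The assumptions hold in particular
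\begin{enumerate}
\item[(i)] for an open and dense subset of the data satisfying \eqref{novac}, with respect to the $C^1$-norm of the traces on $\Gamma$;
\item[(ii)] for every vortex sheet ($\rho_0^+=\rho_0^-$ and $u_0^+\cdot n=u_0^-\cdot n$ on $\Gamma$) whose slip has only simple zeros.
\end{enumerate}
\end{theorem}

The jump may be large, the wave pattern may change its type along $\Gamma$, and there is no restriction on the Mach number. The proof takes place near $\Gamma$, so it applies also in the periodic setting.

The theorem has its limits. It is local in time, and the velocity is highly irregular in $\{|r|<At\}$. It does not cover vacuum, or shock-free data whose slip vanishes on an open subset of $\Gamma$. In the latter case the conclusion can fail, since the solution may be unique \cite{luoyu}.

The paper is arranged as follows. In Section \ref{s:sub} we define subsolutions and reduce Theorem \ref{Mth} to the construction of an approximate solution whose errors, as $t\to0$, are small compared with its dissipation (Theorem \ref{Subs}). The linear estimate needed for this is proved in Section \ref{s:G}. In Section \ref{s:app} we expand the wave pattern at $t=0$. In Section \ref{s:layer} we extract energy from the slip and complete the proof.

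\section{Subsolutions for the Euler equations}\label{s:sub}

We collect density, momentum and momentum flux into a symmetric space-time tensor,
$$
T=\begin{pmatrix}\rho&m^t\\m&S\end{pmatrix},\qquad\Div T=(\partial_t\rho+\dv m,\ \partial_tm+\dv S).
$$
With $\kappa=\frac1{\gamma-1}-\frac d2$ we define, for $\rho>0$,
$$
R(T)=S-\frac{m\otimes m}{\rho}-p(\rho)I,\quad E(T)=\tfrac12\tr S+\kappa p(\rho),\quad\cQ(T)=(E(T)+p(\rho))\frac m\rho.
$$
The function $R$ is concave. We write $T(\rho,u)$ for the tensor with $m=\rho u$ and $R=0$. On such tensors $E$ and $\cQ$ are the energy and the flux in \eqref{E3}. Set $T^\pm=T(U^\pm)$.

\begin{definition}\label{d:sub}
A bounded pair $(T,Q)$ on $\R^d\times(0,t_*)$ with $\inf\rho>0$ is a \emph{subsolution} if there are a bounded open set $\cU\neq\emptyset$ and a constant $C$ such that
\begin{enumerate}
\item[(i)] $\Div T=0$ and $\partial_tE(T)+\dv Q\leq0$, with initial values given by $U_0$;
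\item[(ii)] $R(T)=0$ and $Q=\cQ(T)$ almost everywhere outside $\cU$;
\item[(iii)] $(T,Q)$ is continuous in $\cU$, and at each point of $\cU$ there is $\lambda\in(0,1]$ with
$$
\lambda I\leq R(T)\leq C\lambda I,\qquad|Q-\cQ(T)|\leq C\lambda.
$$
\end{enumerate}
\end{definition}

The idea of treating the energy flux as a further unknown in the scheme of \cite{dls} is due to Gebhard and Kolumb\'an \cite{gk} and, for compressible flow, to Markfelder \cite{markfelder}. We include a proof of the following variant, because we need bounds that are uniform as $\lambda\to0$.

\begin{theorem}\label{t:ci}
Given a subsolution, there are infinitely many entropy solutions which have the same density and coincide with it outside $\cU$.
\end{theorem}

\begin{proof}
Let $z=(m,S,Q)$. Denote by $z(\rho,v)$ the value of $z$ for the tensor $T(\rho,v)$ with its flux $\cQ$, and let $K_{\rho,N}=\{z(\rho,v):|v|\leq N\}$. Let $\bar z$ be the given subsolution.

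\subsubsection*{Step 1: The convex hull}
Fix $\rho$ and let $l$ be an affine function with $l(z(\rho,v))\geq0$ for all $v\in\R^d$. Since $Q$ is cubic in $v$, the coefficient of $Q$ in $l$ vanishes. The coefficient $B$ of $S$ is then positive semidefinite. Hence $l(z)=l(z(\rho,m/\rho))+B:R\geq0$ whenever $R>0$. By the Hahn--Banach theorem, the open set $\{R>0\}$ lies in the interior of the convex hull of $\{z(\rho,v):v\in\R^d\}$. Each of its points is therefore interior to the hull of finitely many $z(\rho,v_i)$, and this is stable under small changes of $\rho$ and $z$. So each compact subset of $\{(\rho,z):\rho>0,\,R>0\}$ satisfies $z\in\operatorname{int}\conv K_{\rho,N}$ with a single $N$.

In $\cU$ write $\bar z=(1-\lambda)z(\rho,m/\rho)+\lambda z'$. By (iii), $(\rho,z')$ stays in such a compact set. Thus, for some fixed $N$, we have $\bar z\in\operatorname{int}\conv K$ throughout $\cU$, where $K=K_{\rho(x,t),N}$.

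\subsubsection*{Step 2: Plane waves}
Let $\mathbb A(\zeta)$ be the symbol of the system
\begin{equation}\label{lin}
\dv m=0,\qquad\partial_tm+\dv S=0,\qquad\partial_t\tfrac12\tr S+\dv Q=0.
\end{equation}
Given $v_1,v_2$, choose a unit vector $k\perp v_1-v_2$ and set $\zeta=(-v_1\cdot k,k)$. Then $b=z(\rho,v_1)-z(\rho,v_2)$ lies in $\ker\mathbb A(\zeta)$, and $\mathbb A(\zeta)$ is onto because $k\neq0$. The homogeneous polynomial
$$
\mathbb B=\det(\mathbb A\mathbb A^t)I-\mathbb A^t\operatorname{adj}(\mathbb A\mathbb A^t)\mathbb A
$$
(compare \cite{raita}) satisfies $\mathbb A\mathbb B=0$, and $\mathbb B(\zeta)b$ is a positive multiple of $b$. Applying $\mathbb B(\partial)$ to a localized oscillation gives, for every cut-off function $\phi$, solutions of \eqref{lin} with support in that of $\phi$ and of the form $\phi\,b\sin(i\,\zeta\cdot(t,x))+O(1/i)$, $i\to\infty$.

\subsubsection*{Step 3: The category argument}
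Let $X_0$ be the set of solutions $z\in C_c^\infty(\cU)$ of \eqref{lin} with $\bar z+z\in\operatorname{int}\conv K$ everywhere. Its weak closure $X$ in $L^2$ is compact and metrizable.

Let $z\in X_0$ and let $a$ be the value of $\bar z+z$ at some point. By Carath\'eodory's theorem, $a=\sum_{i=0}^M\lambda_ia_i$ with $a_i\in K$, $\lambda_0$ the largest weight, and $M$ depending only on $d$. Let $b$ be the longest of the vectors $\frac12\lambda_i(a_i-a_0)$. Then $|b|\geq\dist(a,K)/2M$ and $a\pm2b\in\conv K$, so $[a-b,a+b]$ is interior to $\conv K$. By continuity we can add the waves of Step 2 on finitely many disjoint small balls. This gives $z_i\in X_0$ with $z_i\rightharpoonup z$ and
$$
\liminf_{i\to\infty}\|z_i-z\|_{L^2}^2\geq c\int_\cU\dist^2(\bar z+z,K),
$$
where $c>0$ depends only on $d$. The identity $X\to L^2$ is of Baire class one, so its points of continuity are dense. By the last inequality and a diagonal argument, each of them satisfies $\bar z+z\in K$ almost everywhere. Extended by zero, $z$ solves \eqref{lin} in $\R^{1+d}$, so $\bar z+z$ is an entropy solution. Finally, $0\in X$ is a limit of such points and is not one of them, so there are infinitely many.
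\end{proof}

We now set up the notation for approximate solutions. Near $\Gamma$ write
$$
x=y+rn(y),\qquad\xi=r/t,\qquad dx=J\,dy\,dr.
$$
Here $J=\det\Lambda$ and $\Lambda=I+r\nabla_\Gamma n$ acts on $T_y\Gamma$. Fix constants $A_0\geq2$ and $C_0\geq1$. A \emph{chart} is a smooth change of variable $\xi=\varphi(y,t,\sigma)$ with $\varphi=\sigma$ for $|\sigma|\geq A_0$ and
$$
\varphi_\sigma\geq C_0^{-1},\qquad|Z^a(\varphi-\sigma)|+|Z^a\varphi_\sigma|\leq C_0\quad\text{for }|a|\leq4.
$$
The letter $Z$ stands for $t\partial_t$ or $t\partial_y$ \emph{at fixed} $\sigma$, with $\partial_y$ taken from a fixed finite family of vector fields spanning $T\Gamma$. A function is \emph{piecewise smooth} if for $t>0$ it is smooth, up to the boundary, in the regions between finitely many \emph{fronts} $\sigma=\mathrm{const}$. A \emph{piecewise smooth measure} is such a function plus smooth densities on the fronts.

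For a piecewise smooth measure $f$ and fixed $(y,t)$, we regard $fJ\,dr$ as a measure in $\sigma$, and set
$$
\langle f\rangle=\int fJ\,dr,\qquad\|f\|_k=\sum_{|a|\leq k}\int|Z^a(fJ\,dr)|.
$$
For a function $G$, let $|G|_k$ be the sum of the $BV$-norms in $\sigma$ of $Z^aG$, $|a|\leq k$. These quantities are functions of $(y,t)$. Fix $b\in C_c^\infty(-1,1)$ with $b\geq0$ and $\int b=1$, and define
\begin{equation}\label{I}
\cI f=\frac1J\int_{-\infty}^r\Big(fJ-\frac{\langle f\rangle}{t}b\Big(\frac{r'}t\Big)\Big)dr',\quad\text{so that}\quad\dv(n\,\cI f)=f-\frac{\langle f\rangle b(\xi)}{tJ}.
\end{equation}
If $f$ is supported in $\{|\xi|\leq A\}$ with $A\geq1$, then so is $\cI f$. By the chain rule, for $f$ and $G$ supported in $\{|\xi|\leq A_0\}$,
\begin{equation}\label{calc}
|\cI f|_k\leq C\|f\|_k,\qquad\|\nabla_{t,x}G\|_k\leq C|G|_{k+1}\qquad(k\leq2).
\end{equation}

The errors will be measured against a weight. Fix $\omega_0\in C^\infty(\Gamma)$ with $0\leq\omega_0\leq1$. For $L\geq1$ and $t\leq1/L$ set
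\begin{equation}\label{weight}
\omega=\omega_0(y)+L^2t^2,\qquad w=L^{-3}\omega^3.
\end{equation}
Since $|\nabla\omega_0|^2\leq C\omega_0$, we have, uniformly in $L$,
\begin{equation}\label{wbound}
|\partial_t^a\nabla_y^{a'}\omega^k|\leq C\omega^kt^{-a}\omega^{-a'/2},\qquad t\leq\sqrt\omega/L,
\end{equation}
and
\begin{equation}\label{slow}
w(y',\tau)\leq Cw(y,t)\quad\text{for }\tau\leq t,\ |y-y'|\leq3t.
\end{equation}

The following theorem plays the role of \cite[Theorem 2.3]{fs}.

\begin{theorem}\label{Subs}
There is $L_0$, depending only on $\Gamma,\gamma,\omega_0,A_0,C_0$, with the following property. Let $L\geq L_0$. Let $(T',Q')$ be bounded and piecewise smooth in some chart, and equal to $(T^\pm,\cQ(T^\pm))$ for $\pm\xi\geq A_0$. Put $\mu'=\partial_tE(T')+\dv Q'$. Suppose that, for all small $t$,
\begin{gather}
C_0^{-1}\leq\rho'\leq C_0,\qquad|m'|+\|\partial_t\rho'\|_0\leq C_0,\label{c0}\\
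\|\Div T'\|_2\leq C_0w/L,\label{c1}\\
R(T')\geq(\lambda'-C_0w/L)I,\label{c2}\\
\langle\mu'\rangle\leq-w/C_0,\label{c3}\\
\|\mu'\|_0\leq C'w,\qquad|R(T')|+|Q'-\cQ(T')|\leq C'(\lambda'+w),\label{c4}
\end{gather}
with some function $0\leq\lambda'\leq\frac12$ and some constant $C'$. Then there are $A,t_*>0$ and a piecewise smooth subsolution which equals $(T^\pm,\cQ(T^\pm))$ for $\pm r>At$, and for which $\cU$ is $\{|r|<At\}$ with the fronts removed.
\end{theorem}

\begin{proof}
The constants $C$ below are independent of $A,\eps,L$ and $C'$. By \eqref{c1} and Theorem \ref{t:G}, there is a symmetric tensor $G$ supported in $\{|\xi|\leq A_0\}$ with
$$
\Div(T'+G)=0,\qquad|G|+\|\partial_tG\|_0\leq Cw/L.
$$
To make $R$ positive we add a fan. For $2A_0\leq A\leq L$ let
$$
\Phi=\begin{cases}\frac12t^2-r^2/A^2&|r|\leq At/2,\\(t-|r|/A)^2&At/2\leq|r|\leq At,\\0&\text{otherwise}.\end{cases}
$$
This is a $C^{1,1}$ function with $\Phi,\partial_t\Phi\geq0$, and $\partial_t^2\Phi$ takes the values $1$ and $2$ in $\{|r|<At\}$. Let $F$ be the tensor with entries
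$$
\rho_F=\Delta(w\Phi),\qquad m_F=-\nabla\partial_t(w\Phi),\qquad S_F=\partial_t^2(w\Phi)I.
$$
Then $\Div F=0$. Since $w$ is increasing and convex in $t$, \eqref{wbound} gives, in $\{|r|<At\}$,
$$
wI\leq S_F\leq CwI,\qquad|\rho_F|+|m_F|\leq Cw/A,\qquad\|\partial_tF\|_0\leq CAw.
$$

Set $T=T'+G+\eps F$ with $0<\eps<1$, so that $\Div T=0$. For large $L$ we have $\rho\geq1/(2C_0)$. As $R$ is linear in $S$ and Lipschitz in $(\rho,m)$, \eqref{c2} yields
\begin{equation}\label{Rlow}
R(T)\geq\big(\lambda'+\eps w(1-C/A)-Cw/L\big)I\quad\text{in }\{|r|<At\}.
\end{equation}
Next let $\mu=\partial_tE(T)+\dv Q'$. We use
$$
|\partial_t(p(\rho)-p(\rho'))|\leq C|\partial_t(\rho-\rho')|+C\sup_r|\rho-\rho'|\,|\partial_t\rho'|
$$
together with \eqref{c0}, and find
$$
\|\mu-\mu'\|_0\leq C(A\eps+1/L)w.
$$
We now choose $A$ large, then $\eps$ small, and then $L_0$ large. By \eqref{Rlow} and \eqref{c3} we can arrange that $R(T)\geq\lambda I$ with $\lambda=\lambda'+\eps w/4\leq1$, and that $\langle\mu\rangle\leq0$.

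Put $Q=Q'-n\,\cI\mu$. By \eqref{I},
$$
\partial_tE(T)+\dv Q=\frac{\langle\mu\rangle b(\xi)}{tJ}\leq0.
$$
By \eqref{c4}, both $Q-Q'$ and $T-T'$ are bounded by a multiple of $w$. Hence $|R(T)|+|Q-\cQ(T)|$ is bounded by a multiple of $\lambda$. The initial values are attained because $T$ is bounded and equals $T^\pm$ outside $\{|r|\leq At\}$.
\end{proof}

\section{The corrector $G$}\label{s:G}

In this section we invert the divergence on symmetric tensors within the zone $\{|\xi|\leq A_0\}$. The right-hand side may be concentrated on fronts or in thin layers. We need a uniform bound for the solution. Since $E$ is nonlinear in $\rho$, we also need a bound for its time derivative.

\begin{theorem}\label{t:G}
Let $f=(f_0,f_x)$ be a piecewise smooth $\R^{1+d}$-valued measure, supported in $\{|\xi|\leq A_0\}$, with $\|f\|_2\leq w$. Then for small $t$ there is a piecewise smooth symmetric tensor $G$, supported in $\{|\xi|\leq A_0\}$, such that
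$$
\Div G=f,\qquad|G|+\|\partial_tG\|_0\leq Cw.
$$
The constant depends only on $\Gamma,\omega_0,A_0,C_0$.
\end{theorem}

\begin{proof}
We first integrate along the normals. This leaves a remainder which is smooth on the scale $t$, and which we remove by a convolution.

\subsubsection*{Step 1: Integration along normals}
Write $f_x=f_\tau+f_nn$ with $f_\tau\perp n$. For a vector field $g\perp n$ and a scalar $a$,
\begin{align*}
\dv(g\otimes n+n\otimes g)&=(J\Lambda)^{-1}\partial_r(J\Lambda g)+(\dv g)n,\\
\dv(a\,n\otimes n)&=\dv(an)\,n.
\end{align*}
Accordingly we set
$$
a_0=\cI f_0,\qquad g=\Lambda^{-1}\cI(\Lambda f_\tau),\qquad\tilde f=f_n-\partial_ta_0-\dv g,\qquad a_1=\cI\tilde f.
$$
Let $G_1$ have the entries $\rho=0$, $m=a_0n$ and $S=g\otimes n+n\otimes g+a_1n\otimes n$. By \eqref{calc} we obtain in turn $|a_0|_2+|g|_2\leq Cw$, $\|\tilde f\|_1\leq Cw$ and $|a_1|_1\leq Cw$. Thus $|G_1|+\|\partial_tG_1\|_0\leq Cw$. By \eqref{I},
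$$
H:=f-\Div G_1=\frac{b(\xi)}{tJ}\Big(\langle f_0\rangle,\ \Lambda^{-1}\langle\Lambda f_\tau\rangle+\langle\tilde f\rangle n\Big).
$$
So $H$ is smooth for $t>0$, is supported in $\{|r|\leq t\}$, and satisfies
\begin{equation}\label{Hbound}
|H|\leq Cw/t,\qquad|\nabla_{t,x}H|\leq Cw/t^2.
\end{equation}

\subsubsection*{Step 2: Convolution}
We use a fundamental solution supported in a cone, of the type employed in \cite{maotao}. For $v\in\R^d$ let $\hat v=(1,v)$. Choose $b_0,\dots,b_d\in C_c^\infty(B_1)$ such that $\int b_i(v)\hat v\,dv=e_i$, the $i$-th basis vector of $\R^{1+d}$. Put
$$
K_i(t,x)=t^{-d}\,b_i(v)\,\hat v\otimes\hat v\,\big|_{v=x/t}\quad\text{for }t>0,
$$
and $K_i=0$ otherwise. For a test function $\phi$,
$$
\int K_i\nabla_{t,x}\phi=\int b_i(v)\hat v\int_0^\infty\frac{d}{dt}\phi(t,tv)\,dt\,dv=-e_i\phi(0).
$$
Hence $G_2=\sum_iK_i*H_i$, with $H$ extended by zero to $t\leq0$, is symmetric and solves $\Div G_2=H$. As $r$ is $1$-Lipschitz, $G_2$ is supported in $\{|r|\leq t\}$.

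To estimate $G_2$ near a time $t$, split $H(\cdot,\tau)$ by a smooth cut-off into parts supported in $\tau\geq t/3$ and in $\tau\leq2t/3$. For the first part we let derivatives fall on $H$, and use \eqref{Hbound}, \eqref{slow} and $\int|K_i|\,dx\leq C$. For the second we let them fall on the kernel. There $|K_i|+t|\nabla K_i|\leq Ct^{-d}$, and
$$
\int_{|x-x'|\leq t}|H(x',\tau)|\,dx'\leq Cw(y,t)\,t^{d-1}.
$$
It follows that $G_2$ is smooth for $t>0$, with $|G_2|+t|\nabla_{t,x}G_2|\leq Cw$. The tensor $G=G_1+G_2$ has the required properties.
\end{proof}

\section{Construction of the approximate solution}\label{s:app}

From now on we assume the hypotheses of Theorem \ref{Mth}. The set $\Gamma_0$ is closed and its points are isolated, so it is finite. Let $T^R(y,\xi)$ be the tensor of the Riemann solution at $y$, and let $\cD(y)\geq0$ be its rate of energy dissipation per unit area. We use the following standard facts \cite{dafermos}.
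\begin{itemize}
\item The variation of $T^R(y,\cdot)$ is bounded, and its density is bounded below, uniformly in $y$.
\item The profile depends continuously on $y$ in $L^1_{loc}$. The two states adjacent to the vortex sheet, the speed of the sheet, and $\cD$ are continuous in $y$.
\item The sheet is uniformly separated from the acoustic waves.
\item $\cD(y)>0$ precisely if there is a shock.
\end{itemize}

We begin near $\Gamma_0$, where we expand the wave pattern to sixth order in $t$. Formal expansions of this kind are classical, see \cite{harabetian,alinhac}. They are unaffected by the instability of the sheet. In the next lemma $O(t^k)$ means $t^k$ times a smooth function of $(y,t,\xi)$.

\begin{lemma}\label{l:taylor}
For $y$ near $\Gamma_0$ and small $t$ there are smooth, strictly ordered fronts $\xi=\xi_i(y,t)$, among them a front $\xi_c$, and a function $U^1(y,t,\xi)$ with the following properties. It is smooth between the fronts, up to the fronts and up to $t=0$. It equals $U^\pm$ beyond the outermost fronts, and at $t=0$ it is the Riemann solution. Moreover,
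\begin{enumerate}
\item[(a)] between the fronts, \eqref{E1} and \eqref{E2} hold up to $O(t^6)$;
\item[(b)] across every front other than $\xi_c$, the jump of $U^1$ is $O(t^7)$;
\item[(c)] across $\xi_c$ the jump of $\rho$ is $O(t^7)$, and on either side $(1,u)\cdot\nu=O(t^7)$, where $\nu=\nabla_{t,x}(r-t\xi_c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In local coordinates $y_i$ on $\Gamma$, the equations for $U=(\rho,u)$ read
\begin{equation}\label{quasi}
\partial_tU+\bA(U,y)\partial_rU+\sum_i\bB_i(U,y,r)\partial_iU=0.
\end{equation}
The matrix $\bA$ is diagonalizable. Its eigenvalues are $u\cdot n$ and the simple eigenvalues $\lambda_\mp=u\cdot n\mp c_s$, the latter with eigenvectors $\be_\mp=(\rho,\mp c_sn)$. Let $\Pi$ be the projection along $\be_-$ onto the sum of the other eigenspaces.

Since the points of $\Gamma_0$ are regular, the Riemann solution near them has a fixed shock-free pattern and depends smoothly on $y$. This gives the terms of order zero. We determine the terms of order $k=1,\dots,6$ by induction, and call \emph{known} any smooth expression in terms already determined.

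\subsubsection*{Step 1: The intermediate states}
To the left and right of $\xi_c$ we take polynomials $U_l$ and $U_r$ of degree $6$ in $(t,r)$, with coefficients depending on $y$. Let $\bA_l$ be the value of $\bA$ at $U_l(y,0,0)$. The part of \eqref{quasi} of degree $k-1$ holds if the part of $U_l$ of degree $k$ is
\begin{equation}\label{middle}
t^k\big((\xi-\bA_l)^kW_l+\text{known}\big).
\end{equation}
Here $W_l(y)$, the coefficient of $r^k$, is still free. The same applies to $U_r$, with a free vector $W_r(y)$.

\subsubsection*{Step 2: A rarefaction}
Suppose that the left wave is a rarefaction. We parametrize it by $\tau\in[0,1]$, writing
$$
\xi=\Xi=\sum_kt^k\Xi_k(y,\tau),\qquad U=V=\sum_kt^kV_k(y,\tau).
$$
With $'=\partial_\tau$ and $\bA_0=\bA(V_0,y)$, we have $\Xi_0=\lambda_-(V_0)$, $\Xi_0'>0$ and $(\bA_0-\Xi_0)V_0'=0$, where $V_0'\neq0$. After multiplication by $t\Xi'$, equation \eqref{quasi} becomes
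$$
t\Xi'\Big(\partial_tV+\sum_i\bB_i\partial_iV\Big)+\Big(\bA-\Xi-t\partial_t\Xi-t\sum_i\bB_i\partial_i\Xi\Big)V'=0.
$$
The coefficient of $t^k$ gives
\begin{equation}\label{fan}
k\Xi_0'V_k+(\bA_0-\Xi_0)V_k'+(D\bA_0V_k)V_0'-(k+1)\Xi_kV_0'=\text{known}.
\end{equation}
Write $V_k=aV_0'+\tilde V$ with $\Pi\tilde V=\tilde V$. Differentiating $(\bA_0-\Xi_0)V_0'=0$ shows that the term $aV_0'$ contributes $(k+1)\Xi_0'aV_0'$ to the left-hand side. Since $\bA_0-\Xi_0$ is invertible on the range of $\Pi$, the $\Pi$-component of \eqref{fan} is a regular linear differential equation for $\tilde V$ alone. The remaining component determines $\Xi_k$ once $a$ is chosen.

Matching with $U^-$ at $\tau=0$ prescribes $V_k(y,0)$ as a known quantity. This determines $\tilde V$ and $a(y,0)$. By \eqref{middle}, matching with $U_l$ at $\tau=1$ requires
$$
V_k(y,1)=(\lambda_--\bA_l)^kW_l+\text{known}.
$$
This determines $\Pi W_l$ and $a(y,1)$, and does not involve the $\be_-$-component of $W_l$. We take $a$ affine in $\tau$.

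\subsubsection*{Step 3: An absent wave}
Suppose instead that the left wave is absent. As the front we take the characteristic surface of $U^-$ which issues from $\Gamma$ with speed $\lambda_-$. Let $[U]$ be the restriction of $U_l-U^-$ to this surface, and let $\Pi$ be evaluated at $U_0^-(y)$. We choose $\Pi W_l$ so that the coefficient of $t^k$ in $\Pi[U]$ vanishes. Again the $\be_-$-component of $W_l$ stays free.

Once all orders have been chosen, the whole jump is $O(t^7)$. To see this, subtract the equations for $U_l$ and $U^-$ on the front, and multiply by a smooth left null vector $l$ of the characteristic matrix. This removes the transversal derivatives and leaves
$$
|l\cdot\partial_t[U]|\leq C\big(|[U]|+|\nabla_y[U]|+t^6\big),
$$
where $\partial_t$ and $\nabla_y$ act along the front. The jump vanishes at $t=0$. If $[U]=t^ka(y)\be_-+O(t^{k+1})$ with $1\leq k\leq6$, then the inequality forces $a=0$, because $l\cdot\be_-\neq0$.

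\subsubsection*{Step 4: The vortex sheet}
The right wave is treated in the same way. Two scalars remain free: the $\be_-$-component $a_l$ of $W_l$ and the $\be_+$-component $a_r$ of $W_r$. By \eqref{middle}, on the sheet the coefficients of $t^k$ in $U_l$ and $U_r$ are
$$
c_s^ka_l\be_-+\text{known}\qquad\text{and}\qquad(-c_s)^ka_r\be_++\text{known}.
$$
Condition (c) at order $k$ requires that their densities agree, and that on both sides the normal velocity equals $(k+1)\xi_{c,k}$ plus a known term. Here $\xi_{c,k}$ is the coefficient of $t^k$ in $\xi_c$. The vectors $(\rho,-c_s)$ and $(\rho,c_s)$ are independent, so this determines $a_l$, $a_r$ and $\xi_{c,k}$. The induction is complete, and truncation at order $6$ gives (a)--(c).
\end{proof}

Away from $\Gamma_0$ the terms of order zero will suffice. Choose $\omega_0\in C^\infty(\Gamma)$ with values in $[0,1]$, positive outside $\Gamma_0$, and equal to $|y-y_0|^2$ near each $y_0\in\Gamma_0$. Fix a neighbourhood $\cN$ of $\Gamma_0$ so small that
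\begin{equation}\label{N}
c\,\omega_0\leq|j_0|^2\leq C\omega_0\quad\text{and}\quad\Delta_\Gamma\omega_0\geq1\quad\text{in }\cN,
\end{equation}
and so that there is a cut-off function $\theta$ on $\Gamma$, equal to $1$ on $\cN$ and supported where Lemma \ref{l:taylor} applies. If $\Gamma_0$ is empty, then $\cN=\emptyset$, $\theta=0$ and $\omega_0=1$. Let $A_0$ exceed the moduli of all wave speeds by at least $2$.

Let $T^R_\ell$ be the average of $T^R$ in $y$ and $\xi$ against a smooth probability kernel supported within distance $\ell$. Let $\eta(\xi)$ be smooth and increase from $0$ to $1$ on $[-1,1]$. Define
\begin{align*}
T^\ell&=T_\ell^R(y,\xi)+\eta(\xi)\big(T^+-T^R_\ell(y,\infty)\big)+(1-\eta(\xi))\big(T^--T^R_\ell(y,-\infty)\big),\\
\bar T&=\theta\,T(U^1)+(1-\theta)T^\ell.
\end{align*}
Then $\bar T=T^\pm$ for $\pm\xi\geq A_0$.

We shall fix $L$ first, then $\ell$, and then the length of the time interval. Constants $c,C$ depend only on the data, whereas $C_\ell$ may depend on $L$ and $\ell$. We write $o(1)$ for a quantity which, for fixed $L$, becomes uniformly small if first $\ell$ and then $t$ is taken small. Outside $\cN$ the weight $w$ is bounded below by a positive constant depending on $L$. Hence we may assume that
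\begin{equation}\label{small}
t^7\leq w/L\quad\text{on }\Gamma,\qquad o(1)\leq w/L\quad\text{outside }\cN.
\end{equation}

Extend $\xi_c$ from the support of $\theta$ to a smooth function on $\Gamma\times[0,t_0]$ which differs from the speed of the sheet in $T^R$ by $o(1)$. The fronts of $U^1$ are uniformly separated. We can therefore choose $\varphi$, smooth up to $t=0$, such that these fronts are of the form $\sigma=\mathrm{const}$, such that $\varphi=\xi_c+\sigma$ for $|\sigma|\leq c$, and such that $c\leq\varphi_\sigma\leq C$. If a function of $(y,t,\sigma)$ is smooth in $(y,t)$ up to $t=0$, its $Z$-derivatives are $O(t)$. In particular $\varphi$ is a chart for small $t$, with a constant independent of $L$ and $\ell$.

\begin{lemma}\label{l:bar}
Let $\bar\mu=\partial_tE(\bar T)+\dv\cQ(\bar T)$. For small $t$, the tensor $\bar T$ satisfies \eqref{c0} with a constant depending only on the data. For $y\in\cN$,
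$$
R(\bar T)=0,\qquad\|\Div\bar T\|_2+\|\bar\mu\|_0\leq Ct^7.
$$
For $y\notin\cN$,
$$
R(\bar T)\geq-o(1)I,\quad\|\Div\bar T\|_2=o(1),\quad\|\bar\mu\|_0\leq C_\ell,\quad\langle\bar\mu\rangle=-\cD+o(1).
$$
\end{lemma}

\begin{proof}
The first claim holds because averaging does not increase the variation in $\xi$. On $\cN$, Lemma \ref{l:taylor} shows that the residuals of mass, momentum and energy are $O(t^6)$ on a set of width $O(t)$, and $O(t^7)$ on the fronts. This gives the second claim.

Let $y\notin\cN$. The bound for $R$ follows from concavity. The measure $(\Div\bar T)J\,dr$ is smooth in $(y,t)$ up to $t=0$, so it is enough to estimate its mass at $t=0$. There it equals $(1-\theta)\,\partial_\xi T^\ell\,(-\xi,n)\,d\xi$. The Riemann solution satisfies $\partial_{\xi'}T^R(y',\xi')(-\xi',n(y'))=0$. Hence $\partial_\xi T^R_\ell\,(-\xi,n(y))$ is an average of the measures
$$
\partial_{\xi'}T^R(y',\xi')\,\big(\xi'-\xi,\ n(y)-n(y')\big),
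$$
and has mass $O(\ell)$. The terms containing $\eta$ also contribute $O(\ell)$.

In the same way $\|\bar\mu\|_0\leq C_\ell$, and integration along the normal gives
$$
\langle\bar\mu\rangle=\int_{-A_0}^{A_0}E(\bar T)\big|_{t=0}\,d\xi+\Big[\cQ(\bar T)\cdot n-\xi E(\bar T)\Big]_{\xi=-A_0}^{\xi=A_0}+o(1).
$$
With $T^R$ in place of $\bar T$, the first two terms add up to $-\cD$. Finally, $\bar T|_{t=0}\to T^R$ in $L^1(d\xi)$ as $\ell\to0$, uniformly in $y$.
\end{proof}

\section{The mixing layer}\label{s:layer}

The tensor $\bar T$ has the accuracy required in Theorem \ref{Subs}, but it dissipates energy only at shocks. We now replace the vortex sheet by a thin layer, in which momentum passes from one side to the other. This is the mechanism of \cite{sz}. Here the thickness of the layer has to degenerate at $\Gamma_0$, and part of the released energy has to be carried there along $\Gamma$.

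With $\omega$ and $w$ as in \eqref{weight}, set
$$
\delta=L^{-3}\omega^2,\qquad h=t\delta,\qquad\alpha=\omega/L,\qquad s=\frac{r-t\xi_c}{h}.
$$
Thus $w=\delta\omega$. The layer is $\{|s|\leq2\}$, and in it $s=\sigma/\delta$ if $L$ is large. We record that
\begin{equation}\label{sizes}
h\sqrt\omega+\alpha\delta+\delta^2\sqrt\omega\leq Cw/L,\qquad h+\delta\sqrt\omega+w/L\leq C\alpha/L.
\end{equation}

Let $\nu=\nabla_{t,x}(r-t\xi_c)$ and $\hat n=(0,n)$, so that $\hat n\cdot\nu=1$. We choose a smooth function $\rho_c(y,t)$ and smooth fields $\hat u=(1,\bar u)$, $\hj=(0,j)$ near $\Gamma$ such that
$$
\hat u\cdot\nu=\hj\cdot\nu=0,
$$
and such that $(\rho_c,\bar u\pm j/2)$ approximate the states on the two sides of the sheet. More precisely, for $y\in\cN$ they agree on the sheet with the traces of $U^1$ up to $O(t^7)$, and do not depend on $\ell$. For $y\notin\cN$ they agree with the states in $T^R$ up to $o(1)$. Such fields are obtained by smoothing, and then subtracting multiples of $\hat n$. By \eqref{N}, in the layer and for small $t$,
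\begin{equation}\label{jbound}
t^{k}|\nabla_{t,x}^kj|\leq C\sqrt\omega\qquad(0\leq k\leq5).
\end{equation}
Outside $\cN$, derivatives of $\rho_c,\bar u,j,\xi_c$ are bounded only by $C_\ell$. They will always occur with a factor $t$, and so contribute $o(1)$.

Fix an even function $\chi\in C_c^\infty(-1,1)$ which is a positive constant on $[-\frac12,\frac12]$, is non-increasing on $[0,1]$, and satisfies $|\chi'|\leq\rho_c/2$. Fix also $\psi\in C_c^\infty(-2,2)$ with $0\leq\psi\leq1$ and $\psi=1$ on $[-1,1]$. The functions $\chi$ and $\psi$ will be evaluated at $s$. Set
\begin{equation}\label{beta}
\beta=-|\chi'|+\frac{(\chi')^2}{\rho_c},\qquad k_0=-\frac12\int\beta\,ds\geq\frac{\chi(0)}2.
\end{equation}
The largest terms in the layer are multiples of $\chi'$. Since $\chi'$ has mean zero, their divergence can be removed within the layer.

\begin{lemma}\label{l:odd}
Let $W$ be a smooth symmetric tensor field with $W\nu=0$ which satisfies the bounds \eqref{jbound}. Then there is a symmetric tensor $W^\flat$, supported in $\{|s|\leq1\}$ and with zero density entry, such that
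$$
\sum_{|a|\leq2}|Z^aW^\flat|\leq C\delta\sqrt\omega,\qquad\|\Div(\chi'W+W^\flat)\|_2\leq Cw/L.
$$
The same holds for a space-time vector field $W$ with $W\cdot\nu=0$, and then $W^\flat$ is a multiple of $\hat n$.
\end{lemma}

\begin{proof}
We have $\nabla_{t,x}s=(\nu-s\nabla_{t,x}h)/h$. Hence, regarding $s$ as an independent variable in $g$,
$$
\Div(\chi'W)=h^{-1}\partial_sg,\qquad g=h\chi\Div W-(s\chi'-\chi)W\nabla_{t,x}h.
$$
By \eqref{wbound} and \eqref{jbound}, $g$ is $O(\delta\sqrt\omega)$, and this bound is preserved by $\partial_s$ and by $t\nabla_{t,x}$ at fixed $s$. Put
$$
W^\flat=-\hat n\otimes g-g\otimes\hat n+(g\cdot\nu)\,\hat n\otimes\hat n,
$$
or $W^\flat=-g\hat n$ in the vector case. Then $W^\flat\nu=-g$, so that
$$
\Div W^\flat=-h^{-1}\partial_sg+O(\delta\sqrt\omega/t).
$$
The error term lives on a set of width $O(h)$, so its mass is $O(\delta^2\sqrt\omega)$. Since $Zs=-s\,Z\delta/\delta$, the same bounds hold for the $Z$-derivatives. The lemma follows from \eqref{sizes}.
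\end{proof}

We can now define the tensor $T'$. With $W=\hat u\otimes\hj+\hj\otimes\hat u$, let
\begin{equation}\label{Tprime}
T'=\bar T+\chi'W+W^\flat+\beta\,\hj\otimes\hj+\alpha\psi\,(\hj\otimes\hj-\hat u\otimes\hat u).
\end{equation}
The term $\chi'W$ slows the two streams down relative to each other, and the term with $\beta$ adjusts the stress accordingly. The last term lowers the density slightly, which makes $R$ positive in the layer.

To define the flux, write
$$
E(T')-E(\bar T)=\chi'\,\bar u\cdot j+\tfrac12\beta|j|^2+E_2.
$$
By Lemma \ref{l:odd} and \eqref{sizes}, $|E_2|\leq C\alpha\psi$ and $|ZE_2|\leq C\alpha$. Let $B$ be the value of $(E+p)/\rho$ at the state $(\rho_c,\bar u)$, and set
$$
Y=(\bar u\cdot j)\hat u+B\hj,\qquad V=\chi'Y+Y^\flat+\big(\tfrac12\beta|j|^2+E_2\big)\hat u.
$$
The time component of $V$ is $E(T')-E(\bar T)$. With $V_x$ its spatial part, let
\begin{equation}\label{Qprime}
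Q'=\cQ(\bar T)+V_x+q,\qquad q=-\frac{L^2t\,\delta\,b(\xi)}{J}\,\Lambda\nabla_\Gamma\omega_0.
\end{equation}
The flux $q$ carries energy along $\Gamma$ towards $\Gamma_0$.

\begin{theorem}\label{t:layer}
There is $C_0$, depending only on the data, such that for every sufficiently large $L$, and for $\ell$ small enough depending on $L$, the pair $(T',Q')$ satisfies \eqref{c0}--\eqref{c4} for all small $t$.
\end{theorem}

\begin{proof}
Condition \eqref{c0} follows from Lemma \ref{l:bar}, since $\rho'=\bar\rho-\alpha\psi$ and $m'-\bar m$ is bounded.

\subsubsection*{Step 1: The estimate \eqref{c1}}
The first three terms of \eqref{Tprime} are covered by Lemmas \ref{l:bar} and \ref{l:odd} and by \eqref{small}. The other two annihilate $\nu$, so no factor $1/h$ arises from the normal derivative. As $\hj$ has no time component, \eqref{wbound} gives
$$
|\hj\cdot\nabla_{t,x}s|\leq C|j|\,|\nabla_y\delta|/\delta\leq C.
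$$
Hence $\Div(\beta\,\hj\otimes\hj)=O(\sqrt\omega)$ on $\cN$. The divergence of the last term is $O(\alpha/t)$. The same bounds hold for the $Z$-derivatives. The two contributions to $\|\Div T'\|_2$ are therefore at most $Ch\sqrt\omega$ and $C\alpha\delta$, plus $o(1)$ outside $\cN$. Now \eqref{c1} follows from \eqref{sizes}.

\subsubsection*{Step 2: The estimate \eqref{c2}}
Outside the layer this is contained in Lemma \ref{l:bar}. Inside, we call an error \emph{negligible} if it is $O(\alpha/L)$. By \eqref{small} and \eqref{sizes}, this applies to $h$, $t^7$, $W^\flat$ and, outside $\cN$, to $o(1)$.

For $|s|\geq\frac12$ we have $\bar T=T(\rho_c,\bar u+\operatorname{sgn}(s)j/2)$ up to a negligible error. For $|s|\leq\frac12$, where $\chi'=\beta=0$, the tensor $\bar T$ is a convex combination of these two tensors, again up to a negligible error. A direct computation, using $\operatorname{sgn}(s)\chi'=-|\chi'|$, gives
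$$
T\big(\rho_c,\bar u+\tfrac12\operatorname{sgn}(s)j\big)+\chi'W+\beta\,\hj\otimes\hj=T\Big(\rho_c,\bar u+\Big(\tfrac12\operatorname{sgn}(s)+\frac{\chi'}{\rho_c}\Big)j\Big).
$$
Let $T''$ be the sum of the first four terms in \eqref{Tprime}. It follows that $R(T'')-R(\bar T)$ is negligible, and it vanishes for $|s|\geq1$. It also follows that the velocity $u''$ of $T''$ is $\bar u+\vartheta j$ with $|\vartheta|\leq\frac12$, up to a negligible error. Adding the last term, we get exactly
\begin{align*}
R(T')=R(T'')&+\big(p(\bar\rho)-p(\bar\rho-\alpha\psi)\big)I\\
&+\alpha\psi\Big(j\otimes j-\frac{\bar\rho}{\bar\rho-\alpha\psi}(u''-\bar u)\otimes(u''-\bar u)\Big).
\end{align*}
For large $L$ the last bracket is non-negative up to a negligible error. Since $\psi=1$ for $|s|\leq1$, we conclude that
\begin{equation}\label{Rlayer}
c\,\alpha\psi I\leq R(T')-R(\bar T)\leq C\alpha\psi I.
\end{equation}
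This proves \eqref{c2} with $\lambda'=c\,\alpha\psi$.

\subsubsection*{Step 3: The estimate \eqref{c3}}
Put $E_1=\frac12\beta|j|^2+E_2$. Then
$$
\mu'=\bar\mu+\dv_{t,x}(\chi'Y+Y^\flat)+\dv_{t,x}(E_1\hat u)+\dv q.
$$
By Lemma \ref{l:odd}, the second term has mass at most $Cw/L$. For the third,
$$
\langle\dv_{t,x}(E_1\hat u)\rangle=\partial_t\langle E_1\rangle+\dv_\Gamma\langle E_1\Lambda^{-1}\bar u_\tau\rangle,
$$
where $\bar u_\tau$ is the tangential part of $\bar u$. By \eqref{beta}, with $j$ evaluated on the sheet,
$$
\langle E_1\rangle=-hk_0|j|^2+O(h\alpha),
$$
and similarly for $\langle E_1\Lambda^{-1}\bar u_\tau\rangle$. The remainders are still $O(h\alpha)$ after applying $Z$, so their derivatives are $O(\delta\alpha)$. In the main terms we have $\partial_th\geq\delta$. Every other derivative, whether it falls on $j$, on the smooth coefficients, or on $h$ in the direction $y$, produces $O(h\sqrt\omega)$, or $o(1)$ outside $\cN$. Therefore
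$$
\langle\dv_{t,x}(E_1\hat u)\rangle\leq-k_0\delta|j|^2+Cw/L.
$$
For the last term, $J\dv q=-L^2t\,b(\xi)\dv_\Gamma(\delta\nabla_\Gamma\omega_0)$. Since $\nabla_\Gamma\delta\cdot\nabla_\Gamma\omega_0\geq0$,
$$
\langle\dv q\rangle\leq-\delta L^2t^2\,\Delta_\Gamma\omega_0.
$$

On $\cN$ we have $|j|^2\geq c\,\omega_0-Ct^2$. Hence \eqref{N} and Lemma \ref{l:bar} give
$$
\langle\mu'\rangle\leq-c\,\delta(\omega_0+L^2t^2)+Cw/L=-(c-C/L)w.
$$
Outside $\cN$ we have $\cD+|j_0|^2\geq c$, by compactness and the definition of $\Gamma_0$. Since $\delta\leq1$ and $w\leq2\delta$, we obtain there
$$
\langle\mu'\rangle\leq-\cD-k_0\delta|j_0|^2+Cw/L+o(1)\leq-(c-C/L)w.
$$
This proves \eqref{c3} for large $L$.

\subsubsection*{Step 4: The estimate \eqref{c4}}
Recall that $C'$ may depend on $L$ and $\ell$. Outside $\cN$ there is nothing to prove, since the left-hand sides are bounded and $w$ is bounded below. Let $y\in\cN$.

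As $\hat u\cdot\nu=0$, we have $\dv_{t,x}(E_1\hat u)=O(\omega/t)$ in the layer, so its mass is $O(w)$. Also $\|\dv q\|_0\leq C\delta L^2t^2\leq Cw$. With Step 3 this gives $\|\mu'\|_0\leq Cw$. The bound for $R(T')$ is \eqref{Rlayer}.

It remains to compare the fluxes. For $|s|\leq1$ we have
$$
\bar T=T(\rho_c,\bar u)+O(\sqrt\omega),\qquad T'-\bar T=\chi'W+O(\omega).
$$
The derivative of $\cQ$ at $T(\rho_c,\bar u)$ in the direction $W$ is $(\bar u\cdot j)\bar u+Bj$, which is the spatial part of $Y$. Hence $\cQ(T')-\cQ(\bar T)-V_x=O(\omega)$. For $|s|\geq1$, both $T'-\bar T$ and $V$ are $O(\alpha\psi)$. Finally, $|q|\leq CL^2t\,\delta\sqrt\omega\leq CLw$. Altogether
$$
|Q'-\cQ(T')|\leq CL(\alpha\psi+w),
$$
which completes the proof of \eqref{c4}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Mth}]
The constant $C_0$ in Theorem \ref{t:layer} does not depend on $L$, so we may take $L\geq L_0$. Theorem \ref{Subs} then provides a subsolution, and Theorem \ref{t:ci} provides the solutions.

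In case (ii), condition \eqref{novac} holds and both acoustic waves are absent everywhere. So every point of $\Gamma_0$ is regular.

For (i), consider the data satisfying \eqref{novac} for which $j_0$ is transversal to the zero section of $T\Gamma$, and for which both acoustic waves are non-trivial at the zeros of $j_0$. For such data every point of $\Gamma_0$ is regular, and these conditions are open. Transversality is achieved by a small change of the tangential part of $u_0^+$, after which $j_0$ has finitely many zeros. At a given zero, with the densities and $u_0^-$ fixed, each acoustic wave is absent for at most one value of $u_0^+\cdot n$. A small change of $u_0^+\cdot n$ therefore gives the second condition.
\end{proof}

\end{document}
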